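\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{que}{Question}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\rato}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\numberwithin{equation}{section}

\begin{document}

\title[Equivariant fibrations in zero entropy]{On equivariant fibrations for zero entropy automorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

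\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler threefold whose action on cohomology is virtually unipotent of infinite order. Lo Bianco proved that $f^*$ has a single Jordan block of maximal size on $H^2$. We show that the eigenline of this block is spanned by the fibre class of an equivariant holomorphic fibration onto a curve. In any dimension, and with no algebraicity assumption, we show that such an automorphism preserves a non-trivial fibration, which is holomorphic after an equivariant modification. In dimension five the analogous eigenclass need not come from a fibration.
\end{abstract}

\maketitle

Let $f$ be an automorphism of a compact K\"ahler manifold $X$. Its entropy vanishes exactly when the first dynamical degree $\lambda_1(f)$ equals $1$, and then a power of $f^*$ is unipotent on $H^*(X,\R)$. We call $f$ \emph{parabolic} if in addition $f^*$ has infinite order. For a parabolic automorphism of a threefold, Lo Bianco \cite[first main theorem]{LB19} showed that $f^*$ has exactly one Jordan block of maximal size $m$ on $H^2(X,\R)$, and that $m\in\{3,5\}$.

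On a surface the corresponding block has a geometric origin: by Gizatullin's theorem, its eigenvector is the fibre class of an equivariant fibration. This leads to the following problem, raised in \cite[\S 2.2]{LB19}.

\begin{que}
Must a parabolic automorphism of a compact K\"ahler manifold preserve a fibration?
\end{que}

The numerical side of Lo Bianco's theorem is now understood in all dimensions. Dinh, Lin, Oguiso and Zhang \cite{DLOZ22} proved that $m\leq 2\dim X-1$, and Hu and Jiang \cite{HJ26} obtained sharp growth bounds in higher degrees. These results do not produce fibrations. For the Question on hyperk\"ahler manifolds, see \cite{HKZ15,AV23}.

Our first result has the same hypotheses as Lo Bianco's theorem and identifies the maximal block geometrically.

\begin{THM}
\label{thm:threefolds}
Let $f$ be a parabolic automorphism of a compact K\"ahler threefold $(X,\omega)$, and let $m\in\{3,5\}$ be the size of the maximal Jordan block of $f^*$ on $H^2(X,\R)$. Then there is a holomorphic $f$-equivariant fibration $X\to C$ onto a smooth curve, such that the class of a fibre $F$ spans the eigenline of this block. Moreover $\int_F(f^n)^*\omega\wedge\omega$ grows like $n^{m-3}$.
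\end{THM}

The fibration is defined on $X$ itself; no modification and no iterate is needed. The proof is in Section \ref{sec:threefolds}. Next we answer the Question in every dimension, up to a modification.

\begin{THM}
\label{thm:all}
Let $f$ be a parabolic automorphism of a compact K\"ahler manifold $X$. Then there are compact K\"ahler manifolds $X'$ and $B$ with $0<\dim B<\dim X$, a modification $X'\to X$ to which $f$ lifts as an automorphism, and a holomorphic equivariant fibration $X'\to B$. A power of the induced automorphism of $B$ lies in $\Aut(B)^0$.
\end{THM}

Here $X$ may have algebraic dimension zero, so the fibration cannot be sought through linear systems. We obtain it from a statement on bimeromorphic maps, proved with positive currents.

\begin{THM}
\label{thm:gap}
For every $d\geq1$ there is $\kappa_d>1$ with the following property. If $f$ is a bimeromorphic self-map of a compact K\"ahler manifold $X$ of dimension $d$ and $\lambda_1(f)<\kappa_d$, then there is an equivariant meromorphic fibration $X\rato B$, with $0<\dim B\leq d$, such that the iterates of the induced map of $B$ have bounded degrees.
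\end{THM}

Example \ref{ex:shimura} shows that in dimension $5$ the dominant eigenclass need not be pulled back from the base of any fibration. We do not know whether the modification in Theorem \ref{thm:all} can be avoided when $\dim X\geq4$.

The proof of Theorem \ref{thm:gap} follows the pattern of a transcendence proof: an auxiliary object, an extrapolation, and a zero estimate in the spirit of \cite{Phi86}. The zero estimate adapts to currents the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL95} and the fibrations attached to small Seshadri constants by Nakamaye and by Hwang and Keum \cite{HK03}. The idea of comparing general points of a self-product with its diagonal, where volumes are controlled by slopes of the cotangent bundle, comes from recent work on non-vanishing, which to our knowledge began with OpenAI's preprints on abundance; see the survey \cite{Sur26}. In the non-projective case we depend on the preprints of Ou \cite{Ou25} and of Cao and P\u aun \cite{CaP25}.

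Section \ref{sec:tools} collects the tools and Section \ref{sec:surfaces} recalls the two-dimensional case. Section \ref{sec:zero} contains the zero estimate. Theorems \ref{thm:all} and \ref{thm:gap} are proved in Section \ref{sec:primitive}, and Theorem \ref{thm:threefolds} in Section \ref{sec:threefolds}, which ends with examples.

\section{Notation and main tools}
\label{sec:tools}

In this section $(S,\omega)$ is a connected compact K\"ahler manifold of dimension $n$.

\subsection{Classes, models and fibrations}

A \emph{class} is an element of $H^{1,1}(S,\R)$, and a \emph{current} is a closed positive $(1,1)$-current. We write $\alpha\leq\beta$ if $\beta-\alpha$ contains a current. The Lelong number of a current $T$ at a point $x$ is $\nu(T,x)$, and its generic (that is, minimal) value along a subvariety $Z$ is $\nu(T,Z)$. \emph{Very general} means outside a countable union of proper analytic subsets. The cycle space of $S$ has countably many irreducible components, all compact \cite{Lie78}.

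A \emph{model} of $S$ is a compact K\"ahler manifold with a bimeromorphic morphism onto $S$. Classes on different models are compared after pull-back to a common model. If $g$ is a bimeromorphic self-map, $g^*\alpha$ is a class on a model resolving $g$, and $g^\sharp\alpha$ is its push-forward to $S$. We use $g^\sharp$ for currents too.

By \cite{Pop16}, if $\alpha,\beta$ are nef and $\alpha^n>n\alpha^{n-1}\beta$, then $\alpha-\beta$ is big. In particular
\begin{equation}
\label{eq:morse}
\beta\leq n\,\frac{\alpha^{n-1}\beta}{\alpha^n}\,\alpha\qquad\text{if $\alpha,\beta$ are nef and $\alpha^n>0$.}
\end{equation}

Put $\deg g=g^*\omega\cdot\omega^{n-1}$, so that $\lambda_1(g)=\lim(\deg g^k)^{1/k}$. By log-concavity of the dynamical degrees, $\lambda_1(g^{-1})\leq\lambda_1(g)^{n-1}$. We call $g$ \emph{bounded} if $(\deg g^k)_{k\geq0}$ is bounded. By \eqref{eq:morse}, the order of growth of this sequence does not change if $\omega$ is replaced by a nef and big class on a model. An automorphism which fixes a big class is bounded. A bounded automorphism fixes a K\"ahler class, by averaging, so it has a power in $\Aut(S)^0$ \cite{Lie78}.

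A \emph{fibration} is a dominant meromorphic map $\pi\colon S\rato B$ with irreducible general fibre; we may take $B$ smooth and K\"ahler. It is \emph{equivariant} if $\pi\circ g=g_B\circ\pi$ for a bimeromorphic map $g_B$, and then $\lambda_1(g_B)\leq\lambda_1(g)$. The map $g$ is \emph{primitive} if it has no equivariant fibration with $0<\dim B<n$.

\begin{lemma}
\label{lem:regular}
Let $g$ be an automorphism and $\pi\colon S\rato B$ an equivariant fibration. After replacing $S$ by a model $S'$ and changing $B$ bimeromorphically, $\pi$ is holomorphic and $g,g_B$ are automorphisms. Moreover the image in $S$ of any fibre of $S'\to B$ lies in an effective cycle homologous to the general fibre.
\end{lemma}

\begin{proof}
Let $B_0$ be the closure of the set of general fibres in the cycle space of $S$. It is a compact K\"ahler space \cite{BV89} on which $g$ acts biholomorphically. Take a functorial resolution $B$ of $B_0$, and then one of the universal cycle in $S\times B$.
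\end{proof}

\subsection{Currents and volumes}

A current has \emph{analytic singularities} if its local potentials are $c\log\sum|b_i|+O(1)$, where the $b_i$ generate a coherent ideal.

\begin{thm}[Demailly {\cite[Proposition 3.7]{Dem92}}]
\label{thm:demailly}
Let $T\in\alpha$ be a current and $\eta>0$. Then $\alpha+\eta\omega$ contains a current $T_\eta$ with analytic singularities, less singular than $T$, such that $\nu(T_\eta,x)\geq\nu(T,x)-\eta$ for all $x$.
\end{thm}

\begin{lemma}
\label{lem:restriction}
Let $E\subset S$ be a smooth connected hypersurface, $T\in\alpha$ a current and $\nu=\nu(T,E)$. Then $(\alpha-\nu E)|_E$ contains a current $T'$ with $\nu(T',x)\geq\nu(T,x)-\nu$ for all $x\in E$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:demailly} to $T-\nu[E]$. The approximating currents can be restricted to $E$. Take a weak limit of the restrictions and use the upper semicontinuity of Lelong numbers.
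\end{proof}

The volume is a continuous function on classes, positive exactly on the big cone \cite{Bou02}. The next lemma replaces a dimension count.

\begin{lemma}
\label{lem:volume}
Let $\alpha$ be big and $a>0$. Let $E_i$ be finitely many smooth connected hypersurfaces of models $S_i$, with distinct images in $S$. If
$$n\sum_i\int_0^a\vol\big((\alpha-tE_i)|_{E_i}\big)\,dt<\vol(\alpha),$$
then $\alpha$ contains a current whose pull-back to $S_i$ is $\geq a[E_i]$ for every $i$.
\end{lemma}

\begin{proof}
We use the theorem of Witt Nystr\"om \cite{WN24} and Vu \cite[Theorem 1.1]{Vu23}. If $\beta$ is big and $E$ is a prime divisor, the derivative of $\vol(\beta-tE)$ at $t=0$ is $-n$ times the restricted volume of $\beta$ on $E$. The latter vanishes if $E$ lies in the non-K\"ahler locus of $\beta$. Otherwise it is the supremum of the non-pluripolar masses $\int_E\langle (T|_E)^{n-1}\rangle$, over the currents $T\in\beta$ which can be restricted to $E$.

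Let $E_i'$ be the strict transforms of the $E_i$ on a common model, and subtract them from $\alpha$ one after another. If $T$ is a current in $\alpha-a\sum_{l<i}E_l'-tE_i'$, then $T+a\sum_{l<i}[E_l']+t[E_i']$ is the pull-back of a current $T_i\geq t[E_i]$ on $S_i$. On a Zariski open set meeting $E_i$ we have $T=T_i-t[E_i]$. So the restricted volume on $E_i'$ is at most $\vol((\alpha-tE_i)|_{E_i})$. By the hypothesis the volume stays positive along the whole path, and $\alpha-a\sum E_i'$ is big.
\end{proof}

\subsection{Subsheaves of the cotangent bundle}

Call a nef class $H$ \emph{admissible} if either $K_S\geq0$, or else $S$ is projective, $K_S+H\geq0$ and $H$ is a positive combination of semiample divisors. This property passes to models of $S$, and to $S\times S$ with the sum of the two pull-backs of $H$.

\begin{thm}[Cao--P\u aun, Campana--P\u aun]
\label{thm:cotangent}
If $H$ is admissible, then $c_1(\mc F)\leq K_S+H$ for every coherent subsheaf $\mc F\subset\Omega^1_S$.
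\end{thm}

If $K_S\geq0$, this follows from \cite[Theorem 1.4]{CaP25}: every torsion-free quotient of $\Omega^1_S$ has pseudoeffective determinant. In the other case $H$ is a limit of classes $\Delta\geq H$ of normal crossing $\Q$-divisors with coefficients in $(0,1)$. On an adapted cover, the orbifold cotangent bundle of $(S,\Delta)$ contains $\Omega^1_S$ and has determinant $K_S+\Delta$. Its quotients have non-negative degree on all movable curve classes of $S$ \cite[Theorem 1.3]{CP19}. The duality theorem of \cite{BDPP13} then gives the claim.

Variants of the following lemma appear in \cite{Ou25,CaP25}. We denote by $\Pj(V)$ the bundle of lines of a vector bundle $V$, and by $\xi$ the class of $\mc O(1)$.

\begin{lemma}
\label{lem:slope}
Let $\beta\geq0$ be a class with $c_1(\mc F)\leq\beta$ for all subsheaves $\mc F\subset V^*$. Let $\alpha$ be a class on $S$ and $t\geq0$. If $\alpha+t\xi\geq0$ on $\Pj(V)$, then $\alpha+t\beta\geq0$.
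\end{lemma}

\begin{proof}
Let $\chi$ be a Gauduchon metric with $\int\chi^n=1$, and put $\deg_\chi\gamma=\int\gamma\wedge\chi^{n-1}$. By Lamari's criterion \cite[Lemme 3.3]{Lam99} it suffices to show that $\deg_\chi(\alpha+t\beta)\geq0$ for every such $\chi$.

Fix $\eta>0$. All subsheaves of $V^*$ have slope at most $\deg_\chi\beta$. By \cite[Theorem 1.5]{LZZ}, $V^*$ therefore has a Hermitian metric whose curvature $\mc R$ satisfies
$$\tfrac{i}{2\pi}\mc R\wedge\chi^{n-1}\leq(\deg_\chi\beta+\eta)\,\chi^n\cdot\mathrm{id}.$$
Choose a smooth form $a\in\alpha$ with $a\wedge\chi^{n-1}=(\deg_\chi\alpha)\chi^n$. Write a current of $\alpha+t\xi$ as $a+t\,c_1(\mc O(1))+dd^cu$, using the induced metric on $\mc O(1)$.

The function $u$ attains its maximum at a point $[v_0]$, lying over some $x_0$. Extend $v_0$ to a local holomorphic section $v$ with $\nabla v(x_0)=0$, and pull back by $x\mapsto[v(x)]$. By the maximum principle the form $a+t\,dd^c\log|v|$ is semipositive at $x_0$. At this point $dd^c\log|v|$ is $\frac{i}{2\pi}\mc R$ evaluated on the unit vector dual to $v_0$. Multiplying by $\chi^{n-1}$ gives $\deg_\chi\alpha+t(\deg_\chi\beta+\eta)\geq0$.
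\end{proof}

\section{The case of surfaces}
\label{sec:surfaces}

We shall apply the two-dimensional theorem both to quotients and to invariant divisors of a threefold. It is due to Gizatullin \cite{Giz80} for rational surfaces and to Cantat in general; see \cite{Can14}.

\begin{thm}
\label{thm:gizatullin}
Let $g$ be an unbounded automorphism of a compact K\"ahler surface $S$ with $\lambda_1(g)=1$. Then $\deg g^n$ grows like $n^2$, and $g$ has a unique equivariant fibration onto a curve. This fibration is holomorphic and its general fibre has genus one. If $g^*$ is unipotent, the fibre class spans the image of $(g^*-1)^2$ on $H^2(S,\R)$.
\end{thm}

\section{Lelong numbers along an orbit}
\label{sec:zero}

In this section $g$ is a bimeromorphic self-map of infinite order of a compact K\"ahler manifold $S$ of dimension $n$. We fix an integer $N\geq1$ and a K\"ahler class $Q$ such that
\begin{equation}
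\label{eq:invariance}
(g^j)^\sharp Q\leq6Q\qquad\text{for }|j|\leq N.
\end{equation}
For $y\in S$ very general and $l\geq0$, put
$$w_l(Q,y)=\sup_{T\in Q}\ \min_{|j|\leq l}\nu(T,g^jy).$$
Let $\eps_l(Q)$ be the Seshadri constant of $Q$ at the $2l+1$ points $g^jy$, $|j|\leq l$. This is the largest $\eps$ such that $Q-\eps E$ is nef on their blow-up, $E$ being the total exceptional divisor. We shall see that it does not depend on the very general point $y$. Taking the top self-intersection gives
\begin{equation}
\label{eq:seshadri}
(2l+1)\,\eps_l(Q)^n\leq Q^n.
\end{equation}

\begin{prop}
\label{prop:zero}
Put $C=12^n$ and assume $Cl\leq N$. Then at least one of the following holds.
\begin{enumerate}
\item $w_{Cl}(Q,y)\leq C\eps_l(Q)$ for very general $y$.
\item There is an equivariant fibration $S\rato B$ with $0<\dim B<n$; and if $\eps_l(Q)<\eps_0(Q)$, then $g_B$ has finite order.
\end{enumerate}
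\end{prop}

\begin{proof}
\emph{Step 1: a family of small subvarieties.} Take $y_0$ very general and let $\eps>0$ be the Seshadri constant above. The class $Q-\eps E$ is nef and not K\"ahler. By the Demailly--P\u aun criterion \cite{DP04} it has volume zero on some subvariety of dimension $p\geq1$, which cannot lie in $E$. The image $Z_0\subset S$ of this subvariety satisfies
\begin{equation}
\label{eq:exceptional}
Q^p\cdot Z_0=\eps^p\sum_jm_j,\qquad m_j=\mult_{g^jy_0}Z_0.
\end{equation}
Moving $y_0$ along its orbit, we may assume that $m_0>0$. The index $j$ then runs over an interval $J\subset[-2l,2l]$ of $2l+1$ integers.

Let $U$ be the Zariski open set on which the $g^j$, $j\in J$, are local isomorphisms with distinct values. Consider the pairs $(y,Z)$, where $y\in U$, the cycle $Z$ lies in a fixed component of the cycle space containing $Z_0$, and $\mult_{g^jy}Z\geq m_j$ for $j\in J$. They form an analytic set which is proper over $U$ and Zariski open in a compact one. Let $I$ be an irreducible component through $(y_0,Z_0)$.

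Only countably many sets $I$ arise in this way, and $y_0$ is very general, so $I$ maps onto $U$. By \eqref{eq:exceptional}, the Seshadri constant at the points $g^jy$, $j\in J$, is at most $\eps$ for all $y\in U$. By symmetry it equals $\eps=\eps_l(Q)$ for very general $y$. For very general $(y,Z)\in I$ the cycle $Z$ is reduced and irreducible.

\smallskip
\emph{Step 2: for very general $(y,Z)\in I$ and every current $T\in Q$,}
\begin{equation}
\label{eq:differentiation}
\nu(T,Z)\geq\tau-\eps,\qquad\text{where }\tau=\min_{j\in J}\nu(T,g^jy).
\end{equation}
By Theorem \ref{thm:demailly}, applied with $\omega\in Q$, and a rescaling, we may assume that $T$ has analytic singularities $c\log|\mathfrak b|$. Write $\nu=\nu(T,Z)=cr$, and assume $\nu<\tau$.

Over a smooth Zariski open subset of $I$, resolve simultaneously the strict transforms of the $Z$ in the blow-ups of the points $g^jy$. We get a smooth family $\mc Z$ with an evaluation map $e\colon\mc Z\to S$, which is dominant because $y\in Z$. Let $\tilde Z$ be the fibre over our very general pair, and let $s$ be local coordinates on $I$ centred there. The map $e$ is a submersion at a general point of $\tilde Z$. Hence $e^*\mathfrak b$ vanishes to order exactly $r$ along $\tilde Z$, and for $b\in\mathfrak b$ we can write
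$$e^*b=\sum_{|k|=r}b_ks^k+O(|s|^{r+1})$$
with $b_k$ holomorphic on $\tilde Z$. Let $h$ be a local function on $\mc Z$ whose restriction to $\tilde Z$ defines the pull-back of $E$. Near the preimage of $g^jy$ we have $e^*\mathfrak b\subset(h,s)^\rho$ with $c\rho\geq\tau$. So every $b_k$ is divisible by $h^{\rho-r}$.

Blow up $\tilde Z$ in $\mc Z$. The exceptional divisor is the product of $\tilde Z$ with a projective space. Subtract $\nu$ times this divisor from the pull-back of $T$, and restrict to $\tilde Z\times\{v\}$ for general $v$. We obtain a current in $Q|_{\tilde Z}$ whose singularities are given by the functions $\sum b_kv^k$. Thus $Q-(\tau-\nu)E\geq0$ on $\tilde Z$. Intersecting with $(Q-\eps E)^{p-1}$ gives
$$(\tau-\nu)\,\eps^{p-1}\sum_jm_j\leq Q^p\cdot Z=\eps^p\sum_jm_j,$$
which is \eqref{eq:differentiation}.

\smallskip
\emph{Step 3: chains.} Call \emph{relation} an irreducible analytic set $R\subset S\times S$ containing the diagonal, and put $R_y=\{z:(y,z)\in R\}$. For general $y$, every irreducible component of $R_y$ passes through $y$. Indeed, let $S'\to S$ be the finite part of the Stein factorization of the first projection on the normalization of $R$. The preimage of the diagonal dominates $S$, so it maps onto the irreducible space $S'$.

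Say that $R$ has \emph{type} $(c,r)$ if, for very general $(y,z)\in R$,
$$\nu(T,z)\geq\min_{|j|\leq r}\nu(T,g^jy)-c\qquad\text{for all }T\in Q.$$
The pairs $(y,z)$ with $(y,Z)\in I$ and $z\in Z$ sweep out a relation $R_0$ of dimension $>n$. By Step 2 it has type $(\eps,2l)$.

For $|i|\leq N$ fix a current $T_i\in6Q-(g^i)^\sharp Q$. Its Lelong numbers vanish at very general points. Applying the definition to $\frac16((g^i)^\sharp T+T_i)$, we see that a relation of type $(c,r)$ also satisfies
\begin{equation}
\label{eq:shift}
\nu(T,g^iz)\geq\min_{|j|\leq r}\nu(T,g^{i+j}y)-6c\qquad\text{for }|i|\leq N.
\end{equation}
So both $R'=R$ and $R'=(g\times g)R$ have type $(6c,r)$.

For either choice of $R'$, consider the triples $(y,z,u)$ with $(y,z)\in R$ and $(z,u)\in R'$, where $z$ lies in a Zariski open set over which both projections to $z$ are flat. Each irreducible component of this set dominates both $R$ and $R'$. It contains the general triple $(y,z,z)$, since all components of $R'_z$ pass through $z$. Its projection to $(y,u)$ therefore closes up to a relation $R''\supset R$. If $r\leq N$, then $R''$ has type $(12c,2r)$ by \eqref{eq:shift}.

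Start from $R_0$, and replace $R$ by some $R''\neq R$ as long as this is possible. Each step raises the dimension, so there are fewer than $n$ steps. We reach a relation $R\supset R_0$ of type $(C\eps,Cl)$ for which every $R''$ equals $R$.

If $R=S\times S$, then for a given $T$ we can choose $z$ with $\nu(T,z)=0$, and (1) follows.

Otherwise, $R'_z\subset R_y$ for general $(y,z)\in R$. These two sets have the same pure dimension, all components of $R'_z$ contain $z$, and $z$ lies on only one component of $R_y$. Taking $R'=R$, we find that the general $R_z$ is irreducible and that $R_z=R_y$. Hence the meromorphic map $\pi\colon y\mapsto[R_y]$ to the cycle space is a fibration onto its image $B$, with fibres $R_y$, and $0<\dim B<n$. Taking $R'=(g\times g)R$, we find $(g\times g)R=R$, so $\pi$ is equivariant.

Finally assume $\eps<\eps_0(Q)$. By \eqref{eq:exceptional}, $m_j>0$ for some $j\neq0$. Then $R_0$ contains the graph of $g^j$, so $\pi\circ g^j=\pi$.
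\end{proof}

\section{Bimeromorphic maps: the primitive case, proof of Theorems \ref{thm:all} and \ref{thm:gap}}
\label{sec:primitive}

Both theorems follow from the next statement.

\begin{thm}
\label{thm:primitive}
For each $d\geq2$ there is an integer $N$ such that every primitive bimeromorphic self-map $f$ of a compact K\"ahler manifold $X$ of dimension $d$ with $\lambda_1(f)^{dN}<2$ is bounded.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:all} and \ref{thm:gap}]
Among the equivariant fibrations $X\rato B$ with $\dim B>0$, the identity included, choose one with $\dim B$ minimal. Then $f_B$ is primitive and $\lambda_1(f_B)\leq\lambda_1(f)$. Since maps of curves are bounded, Theorem \ref{thm:gap} follows. A parabolic automorphism is unbounded, so in that case $\dim B<\dim X$, and Lemma \ref{lem:regular} gives Theorem \ref{thm:all}.
\end{proof}

For the rest of the section, $f$ is primitive and unbounded, and $\lambda_1(f)^{dN}<2$. We look for a contradiction when $N$ is large in terms of $d$. The letters $c,C$ denote positive constants which depend only on $d$, and in particular not on $N$, and which may change from line to line. The plan is as follows.
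\begin{enumerate}
\item In \S\ref{sec:polarization} we build a K\"ahler class which is almost invariant and which controls the cotangent bundle.
\item In \S\ref{sec:product} we apply the zero estimate to $g=f\times f$.
\item In \S\ref{sec:auxiliary} we construct a current on $X^4$ which is singular along the graphs of a few iterates of $g$. After exchanging two coordinates it is singular along far more graphs, and this violates the zero estimate.
\end{enumerate}

\subsection{An almost invariant K\"ahler class}
\label{sec:polarization}

\begin{lemma}
\label{lem:polarization}
After replacing $X$ by a model, there are an admissible class $H$, an effective $\R$-divisor $D$ and a K\"ahler class $Q$ with the following properties, where $P=K_X+H$ and $v=(Q^d)^{1/d}$.
\begin{enumerate}
\item $Q\leq2P$, the class $Q-(P-D)$ is K\"ahler, and every current in $P$ is $\geq[D]$.
\item $(f^j)^\sharp Q\leq6Q$ for $|j|\leq N$.
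\item $v\leq C$ and $\eps_0(Q)\geq cv$.
\item $w_l(Q,x)\leq Cv\,l^{-1/d}$ for $1\leq l\leq N$ and very general $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K_X$ is not pseudoeffective, then $X$ is uniruled \cite[Theorem 1.1]{Ou25}. Its rational quotient \cite{Cam92} is equivariant, so $X$ is rationally connected, hence projective. In this case we take $\omega$ ample.

Put $\kappa=2^{1/N}$, so that $\lambda_1(f^{\pm1})<\kappa$. Let $\omega_i=(f^i)^*\omega$ and $H_0=\sum_{|i|\leq r}\kappa^{-|i|}\omega_i$. Comparing coefficients,
$$(f^{\pm1})^*H_0\leq\kappa H_0-(\kappa-\kappa^{-1})\omega+\kappa^{-r}\omega_{\pm(r+1)}.$$
By \eqref{eq:morse} the right side is $\leq\kappa H_0$ for large $r$. Then $(f^j)^*H_0\leq2H_0$ for $|j|\leq N$. Replace $X$ by a model on which $H_0$ is defined.

We set $H=tH_0$, with $t>0$ chosen as follows. As $f$ has infinite order, $K_X$ is not big. If $K_X\geq0$, take $t$ so small that $\vol(K_X+H)\leq1$. Otherwise take $t=2t_0$, where $t_0$ is the least number with $K_X+t_0H_0\geq0$. In both cases $H$ is admissible and $H\leq2P$, so $P$ is big. Since $(f^j)^\sharp K_X\leq K_X$, we also have $(f^j)^\sharp P\leq K_X+2H\leq3P$ for $|j|\leq N$. All this remains true on higher models.

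Apply Theorem \ref{thm:demailly}, with small $\eta$, to a current with minimal singularities in $P$. On a model $X'$ the resulting current is the sum of a divisor $[D_0]$ and a current with bounded potentials, whose class is nef. Let $Q$ be this nef class plus a small K\"ahler class, and put $D=D_0+K_{X'/X}$. Every current in $K_{X'}+H$ is the sum of $[K_{X'/X}]$ and the pull-back of a current in $P$. So (1) holds on $X'$, which we rename $X$.

Now $(f^j)^\sharp Q\leq6P$. The class $(f^j)^\sharp Q$ contains a current which charges no divisor, namely the image of a K\"ahler form. By (1), any current in $6P-(f^j)^\sharp Q$ is therefore $\geq6[D]$. Hence $(f^j)^\sharp Q\leq6(P-D)\leq6Q$, which is (2).

Since $f$ is primitive, the first alternative of Proposition \ref{prop:zero} always holds. With \eqref{eq:seshadri} this gives (4). Lemma \ref{lem:volume} for the blow-up of a point gives $v\leq w_0(Q,x)$, so $v\leq C\eps_0(Q)$.

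It remains to bound $v$. If $K_X\geq0$, then $v\leq2$. Otherwise $K_X+H/4$ is not pseudoeffective, so by \cite{BDPP13} it is negative on a covering family of curves $\Gamma$. By bend-and-break \cite{MM86}, a very general point lies on a rational curve $\ell$ with
$$H\cdot\ell\leq2d\,\frac{H\cdot\Gamma}{-K_X\cdot\Gamma}\leq8d.$$
This curve is free, so $K_X\cdot\ell<0$ and $\eps_0(Q)\leq Q\cdot\ell\leq2P\cdot\ell\leq16d$.
\end{proof}

\subsection{The diagonal action}
\label{sec:product}

Put $Y=X\times X$ and $g=f\times f$. For a class or a divisor $\alpha$ on $X$, let $\alpha_Y$ be the sum of its two pull-backs. Then $Q_Y$ satisfies \eqref{eq:invariance}. The next lemma has an algebraic counterpart in \cite{BMS24}.

\begin{lemma}
\label{lem:product}
There is no $g$-equivariant fibration $h\colon Y\rato B$ with $\dim B>0$ and $g_B$ of finite order.
\end{lemma}

\begin{proof}
Suppose that there is one, and let $r$ be the order of $g_B$. By symmetry we may assume that $h_x=h(x,\cdot)$ is non-constant for general $x$. For general $y$, let $\mc F_y\subsetneq T_yX$ be the intersection of the kernels of the $d_yh_x$. For general $\mathbf x=(x_1,\dots,x_d)\in X^d$, the differential of
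$$\Phi_{\mathbf x}=(h_{x_1},\dots,h_{x_d})\colon X\rato B^d$$
has kernel $\mc F_y$ at a general point $y$. So $\mc F$ is the tangent distribution of a fibration with positive-dimensional base. This fibration is equivariant, because $h_{f(x)}\circ f=g_B\circ h_x$. By primitivity $\mc F=0$.

The pull-back $\gamma_{\mathbf x}$ by $\Phi_{\mathbf x}$ of a fixed K\"ahler class is therefore nef and big on a model. Resolving the $\Phi_{\mathbf x}$ in a family, we see that $\gamma_{\mathbf x}^d$ and $\gamma_{\mathbf x}^{d-1}\omega$ do not depend on the general point $\mathbf x$. By \eqref{eq:morse} there is $A>0$ with $\omega\leq A\gamma_{\mathbf x}$ for all general $\mathbf x$. Fix $\mathbf x$ very general. If $k\equiv s$ modulo $r$, with $0\leq s<r$, then $h\circ g^k=h\circ g^s$, and so
$$(f^k)^*\omega\leq A\,(f^k)^*\gamma_{f^k\mathbf x}=A\,(f^s)^*\gamma_{f^s\mathbf x}.$$
Thus $f$ is bounded, contrary to our assumption.
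\end{proof}

\begin{lemma}
\label{lem:zeroY}
For very general $z\in Y$ we have $w_0(Q_Y,z)\leq Cv$. If $N$ is large in terms of $d$, then also $w_N(Q_Y,z)\leq CvN^{-1/2d}$.
\end{lemma}

\begin{proof}
Let $z=(x_1,x_2)$ and $\eps<\eps_0(Q)$, and fix a K\"ahler form in $Q$. There are potentials $u_1,u_2$ of currents in $Q$, whose only poles are $\eps\log|x-x_1|$ and $\eps\log|x-x_2|$ respectively. The function $\max(u_1(x),u_2(x'))$ is the potential of a current in $Q_Y$ with a single pole of the same type at $z$. Hence $\eps_0(Q_Y)\geq\eps_0(Q)\geq cv$. Also $Q_Y^{2d}\leq(2v)^{2d}$.

If $Q_Y-\tau E\geq0$ on the blow-up of $z$, intersecting with $(Q_Y-\eps_0(Q_Y)E)^{2d-1}$ gives $\tau\leq Cv$. This is the first claim. For the second, apply Proposition \ref{prop:zero} with $l=\lfloor N/12^{2d}\rfloor$. By \eqref{eq:seshadri}, $\eps_l(Q_Y)\leq CvN^{-1/2d}$, which is less than $\eps_0(Q_Y)$ for large $N$. Lemma \ref{lem:product} excludes the second alternative.
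\end{proof}

\subsection{The auxiliary current}
\label{sec:auxiliary}

Let $\Gamma_j\subset Y$ be the graph of $f^j$ and $\Sigma_j\subset Y\times Y$ the graph of $g^j$. Let $\mathbf Q$ be the sum of the four pull-backs of $Q$ to $Y\times Y=X^4$.

For each $j$ choose a model of $X$ resolving $f^j$, and let $Y_j$ be its square. We get morphisms $p,q\colon Y_j\to Y$ with $q=g^j\circ p$. The model $p\times q\colon Y_j\times Y_j\to Y\times Y$ identifies the diagonal with $\Sigma_j$, and is an isomorphism near a general point of it. Blow up the diagonal. The exceptional divisor is $E_j=\Pj(T_{Y_j})$, and
$$(\mathbf Q-tE_j)|_{E_j}=\alpha_j+t\xi,\qquad\alpha_j=p^*Q_Y+q^*Q_Y.$$
We view $E_j$ as a space over $Y$ by means of $p$.

\begin{lemma}
\label{lem:key}
Let $|j|\leq N$ and $0\leq t\leq1$. Let $(Z_i)$ be either a single very general point of $Y$, or finitely many of the graphs $\Gamma_i$. Suppose that a current in $\alpha_j+t\xi$ has Lelong number $\geq\tau$ at all points of $E_j$ above a general point of each $Z_i$. Then $15Q_Y$ contains a current $T$ with $\nu(T,Z_i)\geq\tau-2dt$ for all $i$.
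\end{lemma}

\begin{proof}
The map $p$ is an isomorphism over a general point of $Z_i$. Choose a model $\mu\colon Y'\to Y_j$ which, over such a point, is the blow-up of $Z_i$, with exceptional divisor $F_i$. Pulling back the current gives $\alpha_j-\tau\sum F_i+t\xi\geq0$ on $\Pj(\mu^*T_{Y_j})$. As $\mu^*\Omega^1_{Y_j}\subset\Omega^1_{Y'}$, Theorem \ref{thm:cotangent} and Lemma \ref{lem:slope} give
$$\alpha_j-\tau\sum_iF_i+t(K_{Y'}+H_Y)\geq0.$$
Push a current of this class forward to $Y$. The coefficient of $F_i$ in $K_{Y'/Y}$ is less than $2d$, so the result has Lelong number at least $\tau-2dt$ along $Z_i$. Its class is
$$Q_Y+(g^j)^\sharp Q_Y+tP_Y\leq15P_Y.$$
Adding a current, we may assume that it lies in $15P_Y$.

If $V$ is the largest non-positive potential of a current in $P$, then $V(x)+V(x')$ is the largest one for $P_Y$, as one sees by fixing each variable in turn. So every current in $15P_Y$ is $\geq15[D_Y]$. Subtract this divisor, which contains no $Z_i$, and add a K\"ahler form in $15(Q_Y-P_Y+D_Y)$.
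\end{proof}

\begin{lemma}
\label{lem:siegel}
There is $c_0>0$, depending only on $d$, such that $c_0v\leq1$ and the following holds. For $1\leq l\leq N$, the class $\mathbf Q$ contains a current $\Theta$ with
$$\nu(\Theta,\Sigma_i)\geq c_0v\,l^{-1/2d}\qquad\text{for }|i|\leq l.$$
\end{lemma}

\begin{proof}
Put $n=2d$ and let $0\leq t\leq\min(1,v)$. Let $\Pi\cong\Pj^{n-1}$ be a very general fibre of $E_i\to Y$. By Lemmas \ref{lem:key} and \ref{lem:zeroY}, every current in $\alpha_i+t\xi$ has generic Lelong number less than $Cv$ along $\Pi$.

The blow-up of $\Pi$ in $E_i$ has exceptional divisor $F=\Pj^{n-1}\times\Pj^{n-1}$, on which $\alpha_i+t\xi-sF$ has bidegree $(t,s)$. Applying Lemma \ref{lem:volume} on $E_i$, in its contrapositive form, we get
$$\vol(\alpha_i+t\xi)\leq C\int_0^{Cv}(ts)^{n-1}ds\leq Ct^{n-1}v^n.$$
So for $a\leq\min(1,v)$,
$$2n\sum_{|i|\leq l}\int_0^a\vol(\alpha_i+t\xi)\,dt\leq C\,l\,a^nv^n.$$
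Take $a=c_0v\,l^{-1/n}$ with $c_0$ small; then $a\leq c_0v\leq\min(1,v)$, because $v\leq C$. The right side is less than $v^{2n}\leq\vol(\mathbf Q)$, and Lemma \ref{lem:volume} on $Y\times Y$ provides $\Theta$.
\end{proof}

Let $\iota$ be the involution of $X^4$ which exchanges the second and third coordinates. It preserves $\mathbf Q$.

\begin{lemma}
\label{lem:extrapolation}
Let $1\leq l\leq N$ and $0<a\leq1$. Let $\Theta\in\mathbf Q$ satisfy $\nu(\Theta,\Sigma_i)\geq a$ for $|i|\leq l$. Then
$$(2d+1)\,\nu(\iota^*\Theta,\Sigma_j)\geq a-Cv\,l^{-1/d}\qquad\text{for all }|j|\leq N.$$
\end{lemma}

\begin{proof}
Put $\nu=\nu(\iota^*\Theta,\Sigma_j)$; we may assume $\nu<a$. The point of $\Sigma_j$ above a general point $(x,f^ix)$ of $\Gamma_i$ is $(x,f^ix,f^jx,f^{i+j}x)$, and $\iota$ sends it into $\Sigma_i$. So $\iota^*\Theta$ has Lelong number at least $a$ there when $|i|\leq l$.

Pull $\iota^*\Theta$ back to the model containing $E_j$; this does not decrease Lelong numbers. Lemma \ref{lem:restriction} gives a current in $\alpha_j+\nu\xi$ with Lelong numbers at least $a-\nu$ above the general points of these $\Gamma_i$. By Lemma \ref{lem:key}, some current in $15Q_Y$ has Lelong number at least $a-(2d+1)\nu$ along each of them. Restricting to $\{x\}\times X$ for almost every $x$ gives $a-(2d+1)\nu\leq15\,w_l(Q,x)$. We conclude by Lemma \ref{lem:polarization}(4).
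\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primitive}]
Since $l^{-1/d}=o(l^{-1/2d})$, we can fix $l$, depending only on $d$, such that the error term in Lemma \ref{lem:extrapolation} is at most half of $a=c_0v\,l^{-1/2d}$. Let $N\geq l$, and take $\Theta$ from Lemma \ref{lem:siegel}. Then $\nu(\iota^*\Theta,\Sigma_j)\geq a/(4d+2)$ for all $|j|\leq N$. Restrict $\iota^*\Theta$ to $\{z\}\times Y$ for almost every $z$. By Lemma \ref{lem:zeroY},
$$\frac{c_0v\,l^{-1/2d}}{4d+2}\leq w_N(Q_Y,z)\leq CvN^{-1/2d}.$$
This fails when $N$ is large in terms of $d$.
\end{proof}

\section{Automorphisms of threefolds: proof of Theorem \ref{thm:threefolds}}
\label{sec:threefolds}

In this section $f$ is a parabolic automorphism of a compact K\"ahler threefold $X$. A fibration onto a curve is determined by the ray of its fibre class, and $f^*$ preserves the eigenline of the maximal block. We may therefore replace $f$ by an iterate whenever convenient, and we assume that $f^*$ is unipotent.

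\subsection{The dominant class}

By Lo Bianco's theorem, the image of $(f^*-1)^{m-1}$ on $H^2(X,\R)$ is a line. It is rational and of type $(1,1)$, and it is spanned by the nef class
$$\theta=\lim_{n\to\infty}n^{1-m}(f^n)^*\omega.$$
By Poincar\'e duality $(f^n)^*\omega^2=O(n^{m-1})$, so $\theta^2=0$. Since $\theta$ lies in the image of $f^*-1$,
\begin{equation}
\label{eq:orthogonal}
\theta\cdot\gamma=0\qquad\text{for every invariant }\gamma\in H^4(X,\R).
\end{equation}
For a class $\alpha$, the Hodge index theorem gives
\begin{equation}
\label{eq:hodge}
\theta\,\alpha\,\omega=0\ \text{ and }\ \alpha^2\omega\geq0\quad\Longrightarrow\quad\alpha\in\R\theta.
\end{equation}

Call \emph{equivariant cover} a generically finite surjective morphism $\mu\colon X'\to X$ from a compact K\"ahler manifold, such that an iterate of $f$ lifts to an automorphism of $X'$. The lift has the same $m$, and its eigenline is spanned by $\mu^*\theta$, which we still denote by $\theta$.

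\begin{lemma}
\label{lem:descent}
Suppose that some equivariant cover $X'$ has a non-constant holomorphic map to a curve, with fibre class in $\R\theta$. Then Theorem \ref{thm:threefolds} holds for $X$.
\end{lemma}

\begin{proof}
After a Stein factorization the general fibres are irreducible. Their images form a covering family of prime divisors of $X$ with class in $\R\theta$. As $\theta^2=0$, two distinct general members are disjoint. Let $C$ be the normalization of the curve which they trace in the cycle space. The incidence variety in $X\times C$ projects bimeromorphically onto $X$. This projection is finite, since no point lies on all members, so it is an isomorphism. This gives the fibration $X\to C$.

It remains to find the degree of the polynomial $(f^n)^*\omega\cdot\theta\,\omega$, which is positive for all $n\in\Z$. If $m=3$, the degree is even and less than $2$. If $m=5$, write $(f^n)^*\omega=\sum_{i\leq4}n^ia_i$ with $a_4=\theta$. The coefficients of $n^7$ and $n^6$ in $(f^n)^*\omega^2\cdot\omega$ vanish, so $a_3\theta\,\omega=0$ and $2a_2\theta\,\omega=-a_3^2\omega$. Since $f^*a_3=a_3+4\theta$, we have $a_3\notin\R\theta$, and $a_3^2\omega<0$ by \eqref{eq:hodge}. The degree is therefore $2$.
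\end{proof}

From now on we freely replace $X$ by equivariant covers. By Theorem \ref{thm:all} we may assume that there is a holomorphic equivariant fibration $\pi\colon X\to B$, with $\dim B\in\{1,2\}$, such that the pull-back $\beta$ of a K\"ahler class of $B$ is invariant.

\subsection{The case $m=5$}

The form $(a,b)\mapsto ab\beta$ on $H^{1,1}(X,\R)$ is invariant. It is a limit of Lorentzian forms and is positive on $\omega$, so it has exactly one positive eigenvalue. A unipotent isometry of its non-degenerate quotient has Jordan blocks of size at most $3$. Hence $(f^n)^*\omega\cdot\omega\beta=O(n^2)$, and $\theta\beta\omega=0$. By \eqref{eq:hodge}, $\beta\in\R\theta$. So $\beta^2=0$, $B$ is a curve, and Lemma \ref{lem:descent} applies.

\subsection{The case $m=3$: fibrations onto a surface}

We now assume $m=3$. Let $E\subset X$ be an invariant prime divisor and $\tilde E$ an equivariant resolution. By Theorem \ref{thm:gizatullin} there are two possibilities. Either $\theta E\omega=0$ and $f$ is bounded on $\tilde E$; or $\theta E\omega>0$ and $\theta|_{\tilde E}$ is a positive multiple of the fibre class of an equivariant genus one fibration of $\tilde E$.

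\begin{prop}
\label{prop:surface}
Suppose that there is an equivariant fibration $\psi\colon X\rato S$ onto a surface such that $\theta$ has degree zero on the general fibre. Then Theorem \ref{thm:threefolds} holds.
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular} we may assume that $\psi$ is holomorphic, that $f_S$ is an automorphism, and that the nef class $\theta$ is numerically trivial on every fibre. If $f_S$ is unbounded, the pull-back of the fibre class given by Theorem \ref{thm:gizatullin} lies in the image $\R\theta$ of $(f^*-1)^2$, and Lemma \ref{lem:descent} applies.

So we may assume that $f_S$ acts trivially on cohomology. Let $\delta$ be the pull-back of a K\"ahler class of $S$. Suppose that $K_X\delta^2\neq0$. Write $\pm K_X=a-b$ with $a,b$ K\"ahler and $(a-b)\delta^2>0$. Then
$$(a+t\delta)^3-3(a+t\delta)^2b=3t^2(a-b)\delta^2+O(t).$$
So the invariant class $\pm K_X+t\delta$ is big for large $t$, which is impossible. Hence the general fibre of $\psi$ has genus one. Its $j$-invariant is an invariant meromorphic function $j$ on $S$.

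\smallskip
\emph{Case 1: $j$ is not constant.} After equivariant blow-ups, $j\colon S\to\Pj^1$ is holomorphic. Let $E$ be a component of the fibre of $j\circ\psi$ over $\infty$; we may assume that it is invariant. Suppose that $\theta E\omega>0$. Then $\psi(E)$ is a curve. By \eqref{eq:orthogonal} we have $\theta E\delta=0$, so $\psi$ contracts the genus one fibres of $\tilde E$.

Restrict $\psi$ to a disc transverse to $\psi(E)$ at a general point. We get an elliptic surface whose $j$-invariant has a pole at the origin, and whose central fibre has a component of geometric genus one. This contradicts Kodaira's classification of singular fibres. So $\theta E\omega=0$ for every component $E$. By \eqref{eq:hodge} the fibre class of $j\circ\psi$ lies in $\R\theta$, and Lemma \ref{lem:descent} applies.

\smallskip
\emph{Case 2: $j$ is constant.} Over the regular values of $\psi$, the local system $R^1\psi_*\Z$ has finite monodromy. The map $f_S$ preserves the kernel of the monodromy, so it lifts to the associated finite branched cover of $S$. Passing to an equivariant cover, we may assume that the monodromy is trivial.

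By the global invariant cycle theorem (\cite[4.1.1]{Del71}, with \cite{Fuj80} in the K\"ahler case), $H^1(X,\Q)$ surjects onto the $H^1$ of a general fibre. The kernel is $\psi^*H^1(S,\Q)$. After iteration $f^*$ is trivial on the kernel. It is also trivial on the quotient, being a unipotent automorphism of a Hodge structure of weight one and rank two.

Let $\eta$ be a holomorphic $1$-form which is non-zero on the general fibre, and put $\zeta=f^*\eta-\eta$, so that $f^*\zeta=\zeta$. The class $i\eta\wedge\bar\eta+\delta$ is nef and big, hence not invariant, so $\zeta\neq0$. The image of $f^*-1$ on $H^1(X)$ is a rational sub-Hodge structure spanned by $\zeta$ and $\bar\zeta$. It defines a non-constant map from $X$ to an elliptic curve. The fibre class of this map is proportional to
$$2i\zeta\wedge\bar\zeta=(f^*-1)^2(i\eta\wedge\bar\eta)\in\R\theta,$$
and Lemma \ref{lem:descent} applies again.
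\end{proof}

If $\dim B=2$, then $\theta\beta^2=0$ by \eqref{eq:orthogonal}, and the proposition applies to $\pi$.

\subsection{The case $m=3$: fibrations onto a curve}

Suppose finally that $B$ is a curve. Let $X_t$ be the fibres of $\pi$ and $F$ their class. If $\theta F\omega=0$ we conclude by \eqref{eq:hodge} and Lemma \ref{lem:descent}. So we assume $\theta F\omega>0$. On a smooth fibre, $\theta_t=\theta|_{X_t}$ is then a non-zero nef class on a rational ray, with $\theta_t^2=0$ and, by \eqref{eq:orthogonal}, $K_{X_t}\theta_t=0$. The map $f_B$ may have infinite order, so Theorem \ref{thm:gizatullin} cannot be applied to $X_t$.

\begin{prop}
\label{prop:curves}
The threefold $X$ is covered by curves of $\theta$-degree zero contained in fibres of $\pi$.
\end{prop}

This will finish the proof of Theorem \ref{thm:threefolds}. Indeed, by the Hodge index theorem on $X_t$, such moving curves have class in $\R\theta_t$, and exactly one of them passes through a very general point. So they are the fibres of an equivariant fibration onto a surface, and Proposition \ref{prop:surface} applies.

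\begin{proof}
Suppose first that the general $X_t$ has non-negative Kodaira dimension. As $K_{X_t}\theta_t=0$, the class $\theta_t$ comes from the minimal model and is orthogonal to its canonical class. This excludes Kodaira dimension $2$. In Kodaira dimension $1$, $\theta_t$ vanishes on the fibres of the Iitaka fibration. In Kodaira dimension $0$, the minimal model has a finite \'etale cover by a torus or a K3 surface, where a non-zero rational nef isotropic class is proportional to a fibre class.

If $X_t$ is ruled and irrational, a very general point of $X$ lies on a unique rational curve contained in a fibre. The class of these curves is invariant, and \eqref{eq:orthogonal} applies.

There remains the case where $X_t$ is rational. Then $h^{2,0}(X)=0$, so $X$ is projective, and $\Pic^0(X)=\pi^*\Pic^0(B)$. Let $L$ be an ample line bundle, and put
$$M=f^*L-L,\qquad G=f^*M-M.$$
The class of $G$ is a positive multiple of $\theta$. Replacing $L$ by a multiple, we may assume that
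\begin{equation}
\label{eq:Ginvariant}
f^*G-G\in\pi^*\Pic^0(B).
\end{equation}
By Riemann--Roch, $\theta^2=0$ and \eqref{eq:orthogonal}, for all $k$ we have
\begin{equation}
\label{eq:chi}
\chi(X,kG)=\chi(\mc O_X),\qquad\chi(X,K_X+kG)=-\chi(\mc O_X).
\end{equation}

Suppose that the proposition fails. Then on a very general $X_t$, a line bundle orthogonal to $\theta_t$ has at most one section up to scalars. By Riemann--Roch and Serre duality on $X_t$,
\begin{equation}
\label{eq:cohomology}
(h^0,h^1,h^2)=(1,0,0)\quad\text{for }kG|_{X_t}\ (k\geq0)\text{ and for }(K_X+kG)|_{X_t}\ (k\geq1).
\end{equation}

\smallskip
\emph{Case 1: $f_B$ has a periodic point $b$.} We may assume from the start that $f$ preserves each component of $X_b$. Let $k\geq1$ and $\mc G_k=\mc O_X(K_X+kG)$. By \eqref{eq:cohomology}, $\mc L_k=\pi_*\mc G_k$ is a line bundle and the higher direct images are torsion. The nef class $kG+F$ has non-zero square. So $H^2(X,K_X+kG+F)=0$, by the Kawamata--Viehweg theorem for nef divisors of numerical dimension at least $2$ \cite{Kaw82}. Hence $R^2\pi_*\mc G_k=0$.

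The divisor $K_X+kG-\pi^*\mc L_k$ is effective. Intersecting it with $\theta\omega$ shows that $\deg\mc L_k$ is bounded above. By \eqref{eq:chi}, the length of $R^1\pi_*\mc G_k$ is then bounded. Consequently so is $h^0(X_b,\mc G_k|_{X_b})$, where $X_b$ is the scheme-theoretic fibre, because it exceeds this length by at most $1$.

Choose a component $E$ of $X_b$ with $\theta E\omega>0$, and an equivariant resolution $\rho\colon\tilde E\to E$. The sheaf $\rho_*\mc O(K_{\tilde E})$ embeds in the dualizing sheaf of $E$. The latter embeds in the dualizing sheaf of $X_b$, which is $\mc O(K_X)|_{X_b}$. Therefore
\begin{equation}
\label{eq:bounded}
h^0(\tilde E,K_{\tilde E}+kG)\text{ is bounded as }k\to\infty.
\end{equation}

Let $\varphi\colon\tilde E\to\Gamma$ be the equivariant genus one fibration, and $\sigma$ the induced automorphism of the curve $\Gamma$. We claim that a multiple of $G|_{\tilde E}$ is the pull-back of an ample line bundle on $\Gamma$. Since $\varphi_*\mc O(K_{\tilde E})\neq0$, this contradicts \eqref{eq:bounded}. We already know that the claim holds numerically.

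If $\Gamma=\Pj^1$, then $\tilde E$ has irregularity at most $1$. Irregularity $1$ would make the Albanese map a second equivariant fibration. So $\Pic^0(\tilde E)=0$, and the claim holds.

If $\sigma$ has finite order, an iterate $f^r$ acts by translations on the general fibre of $\varphi$. By the theorem of the square, $((f^r)^*-1)^2L$ is trivial on that fibre. By \eqref{eq:Ginvariant} this bundle equals $r^2G$ on $\tilde E$. Thus $r^2G$ is linearly equivalent to a vertical divisor, and the claim follows from Zariski's lemma.

It remains to exclude that $\Gamma$ is elliptic and $\sigma$ is a translation of infinite order. For $a,a'\in\Pic(\tilde E)$, put $\langle a,a'\rangle=\varphi_*(a\cdot a')\in\Pic(\Gamma)\otimes\Q$. On $\tilde E$ we have $L_n:=(f^n)^*L=L+nM+\binom n2G$, while $\langle L_n,L_n\rangle=(\sigma^n)^*\langle L,L\rangle$ is an affine function of $n$. The coefficients of $n^4$ and $n^3$ give $\langle G,G\rangle=\langle M,G\rangle=0$. Hence $\sigma^*\langle L,G\rangle=\langle L+M,G\rangle=\langle L,G\rangle$. This element has positive degree, so $\sigma$ has finite order, a contradiction.

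\smallskip
\emph{Case 2: $f_B$ has no periodic point.} Then $B$ is elliptic and $\chi(\mc O_X)=0$. Every finite invariant subset of $B$ is empty. So $\pi$ is smooth and, by \eqref{eq:Ginvariant} and semicontinuity, \eqref{eq:cohomology} holds for all $t$. By \eqref{eq:chi}, the line bundles $\pi_*\mc O(G)$ and $\pi_*\mc O(K_X+G)$ have degree $0$.

The unique members $D_t$ of the systems $|G|_{X_t}|$ thus form an invariant effective divisor $D$, with $D-G\in\pi^*\Pic^0(B)$. Serre duality and the Leray spectral sequence give
$$h^1(\mc O_D)\leq h^1(\mc O_X)+h^1(X,K_X+D)\leq2.$$
Since $D$ dominates $B$, the connected algebraic group $A=\Pic^0(D)/\pi^*\Pic^0(B)$ has dimension at most $1$.

As $\theta D\omega=0$, the map $f$ is bounded on every component of $D$, so $M|_D$ is numerically trivial. Hence a multiple $rM|_D$ lies in $\Pic^0(D)$. The endomorphism $f^*-1$ of $A$ sends $rM$ to $rG$, and $rG$ to $0$. It is either zero or has finite kernel; in both cases $rG$ is torsion in $A$. So $kG|_{D_t}$ is trivial for some $k\geq1$. The exact sequence
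$$0\to\mc O_{X_t}((k-1)G)\to\mc O_{X_t}(kG)\to\mc O_{D_t}\to0$$
and \eqref{eq:cohomology} for $k-1$ give $h^0(X_t,kG)\geq2$. This contradicts \eqref{eq:cohomology} for $k$.
\end{proof}

\subsection{Examples}

\begin{ex}
Let $E$ be an elliptic curve and $s\colon C\to E$ a non-constant map from a curve. On $C\times E\times E$, the automorphisms
$$(x,y,z)\mapsto(x,\,y+s(x),\,z),\qquad(x,y,z)\mapsto(x,\,y+s(x),\,z+y)$$
have $m=3$ and $m=5$ respectively. For both, the fibration of Theorem \ref{thm:threefolds} is the projection to $C$, whose genus can be arbitrarily large. On $E^3$, the map $(x,y,z)\mapsto(x+a,y+x,z+y)$, with $a$ non-torsion, acts on the base with infinite order.
\end{ex}

\begin{ex}
\label{ex:shimura}
Let $\mc A\to C$ be the universal abelian surface over a compact Shimura curve with level structure. Let $\Lambda$ be a symmetric relatively ample line bundle, trivial along the zero section. As $[2]^*\Lambda=4\Lambda$ and $[2]$ has degree $16$, we have $\Lambda^3=0$. On the fivefold $X=\mc A\times_C\mc A$ consider $f(y,z)=(y,z+y)$. By the theorem of the cube, $f$ is parabolic, and for a suitable ample class $\omega$ the limit $\theta=\lim n^{-2}(f^n)^*\omega$ is the pull-back of $\Lambda$ by the first projection.

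This class is not the pull-back of a K\"ahler class by any holomorphic map. Otherwise, restricting to $\{z=0\}$ and using $\Lambda^3=0$, we could cover $\mc A$ by curves of $\Lambda$-degree zero. Such curves dominate $C$, so they are geometric points of the generic fibre with N\'eron--Tate height zero. The family has no constant part, even after a finite base change, so these points are torsion by the Lang--N\'eron theorem. There are only countably many of them, a contradiction.
\end{ex}

\begin{thebibliography}{DLOZ22}

\bibitem[AV23]{AV23} E.~Amerik and M.~Verbitsky. Parabolic automorphisms of hyperk\"ahler manifolds. \emph{J. Math. Pures Appl.}, 179, 2023.

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.}, 22, 2013.

\bibitem[BMS24]{BMS24} J.~Bell, R.~Moosa and M.~Satriano. Invariant rational functions under rational transformations. \emph{Selecta Math.}, 30, 2024.

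\bibitem[Bou02]{Bou02} S.~Boucksom. On the volume of a line bundle. \emph{Internat. J. Math.}, 13, 2002.

\bibitem[BV89]{BV89} D.~Barlet and J.~Varouchas. Fonctions holomorphes sur l'espace des cycles. \emph{Bull. Soc. Math. France}, 117, 1989.

\bibitem[Cam92]{Cam92} F.~Campana. Connexit\'e rationnelle des vari\'et\'es de Fano. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 25, 1992.

\bibitem[Can14]{Can14} S.~Cantat. Dynamics of automorphisms of compact complex surfaces. In \emph{Frontiers in complex dynamics}. Princeton University Press, 2014.

\bibitem[CaP25]{CaP25} J.~Cao and M.~P\u aun. Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context. arXiv:2502.02183.

\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun. Foliations with positive slopes and birational stability of orbifold cotangent bundles. \emph{Publ. Math. IH\'ES}, 129, 2019.

\bibitem[Del71]{Del71} P.~Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES}, 40, 1971.

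\bibitem[Dem92]{Dem92} J.-P.~Demailly. Regularization of closed positive currents and intersection theory. \emph{J. Algebraic Geom.}, 1, 1992.

\bibitem[DLOZ22]{DLOZ22} T.-C.~Dinh, H.-Y.~Lin, K.~Oguiso and D.-Q.~Zhang. Zero entropy automorphisms of compact K\"ahler manifolds and dynamical filtrations. \emph{Geom. Funct. Anal.}, 32, 2022.

\bibitem[DP04]{DP04} J.-P.~Demailly and M.~P\u aun. Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold. \emph{Ann. of Math.}, 159, 2004.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld. Local positivity of ample line bundles. \emph{J. Differential Geom.}, 42, 1995.

\bibitem[Fuj80]{Fuj80} A.~Fujiki. Duality of mixed Hodge structures of algebraic varieties. \emph{Publ. Res. Inst. Math. Sci.}, 16, 1980.

\bibitem[Giz80]{Giz80} M.~H.~Gizatullin. Rational $G$-surfaces. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 44, 1980.

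\bibitem[HJ26]{HJ26} F.~Hu and C.~Jiang. Uniform Tur\'an estimates and sharp bounds for degree and mixed orbit growth. arXiv:2609.29877.

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum. Seshadri-exceptional foliations. \emph{Math. Ann.}, 325, 2003.

\bibitem[HKZ15]{HKZ15} F.~Hu, J.~Keum and D.-Q.~Zhang. Criteria for the existence of equivariant fibrations on algebraic surfaces and hyperk\"ahler manifolds and equality of automorphisms up to powers: a dynamical viewpoint. \emph{J. Lond. Math. Soc.}, 92, 2015.

\bibitem[Kaw82]{Kaw82} Y.~Kawamata. A generalization of Kodaira--Ramanujam's vanishing theorem. \emph{Math. Ann.}, 261, 1982.

\bibitem[Lam99]{Lam99} A.~Lamari. Courants k\"ahl\'eriens et surfaces compactes. \emph{Ann. Inst. Fourier}, 49, 1999.

\bibitem[LB19]{LB19} F.~Lo~Bianco. On the cohomological action of automorphisms of compact K\"ahler threefolds. \emph{Bull. Soc. Math. France}, 147, 2019. arXiv:1712.08453.

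\bibitem[Lie78]{Lie78} D.~I.~Lieberman. Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds. In \emph{Fonctions de plusieurs variables complexes III}. Springer, 1978.

\bibitem[LZZ]{LZZ} C.~Li, C.~Zhang and X.~Zhang. Mean curvature positivity and rational connectedness. arXiv:2112.00488.

\bibitem[MM86]{MM86} Y.~Miyaoka and S.~Mori. A numerical criterion for uniruledness. \emph{Ann. of Math.}, 124, 1986.

\bibitem[Ou25]{Ou25} W.~Ou. A characterization of uniruled compact K\"ahler manifolds. arXiv:2501.18088.

\bibitem[Phi86]{Phi86} P.~Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. \emph{Bull. Soc. Math. France}, 114, 1986.

\bibitem[Pop16]{Pop16} D.~Popovici. Sufficient bigness criterion for differences of two nef classes. \emph{Math. Ann.}, 364, 2016.

\bibitem[Sur26]{Sur26} \emph{Jet estimates and canonical non-vanishing -- A survey}. arXiv:2612.21064.

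\bibitem[Vu23]{Vu23} D.-V.~Vu. Derivative of volumes of big cohomology classes. arXiv:2307.15909.

\bibitem[WN24]{WN24} D.~Witt~Nystr\"om. Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes. \emph{J. Differential Geom.}, 128, 2024.

\end{thebibliography}

\end{document}
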